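\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\def\bN{\mathbb N}\def\bR{\mathbb R}\def\bZ{\mathbb Z}\def\bT{\mathbb T}
\def\bx{\mathbf x}\def\by{\mathbf y}\def\bn{\mathbf n}\def\bh{\mathbf h}
\def\bj{\mathbf j}\def\bb{\mathbf b}\def\bt{\mathbf t}\def\bv{\mathbf v}
\def\bbet{{\boldsymbol\beta}}\def\bth{{\boldsymbol\theta}}
\def\bvt{{\boldsymbol\vartheta}}\def\bxi{{\boldsymbol\xi}}\def\bze{{\boldsymbol\zeta}}
\def\cB{\mathcal B}\def\cE{\mathcal E}\def\cI{\mathcal I}\def\cK{\mathcal K}
\def\cO{\mathcal O}\def\cP{\mathcal P}\def\cS{\mathcal S}\def\cT{\mathcal T}\def\cV{\mathcal V}
\def\alp{\alpha}\def\eps{\varepsilon}\def\lam{\lambda}\def\del{\delta}
\def\d{\,\mathrm d}\def\le{\leqslant}\def\ge{\geqslant}

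\begin{document}

\title[Multiplicative approximation on rough graphs]{Parabolic transference and multiplicative diophantine approximation on rough graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11J83 (primary); 11L05, 28A80, 42A16 (secondary)}
\keywords{Littlewood's conjecture, Gallagher's theorem, H\"older graphs, Fourier decay}

\begin{abstract}
We find the exact H\"older regularity needed for the divergence part of Gallagher's theorem. Apart from very well multiplicatively approximable points, it holds on every graph of exponent greater than $1/2$, in every dimension and without curvature. At exponent $1/2$ it can fail. The positive result comes from a transference principle for general measures. This also gives Gallagher's full dichotomy for measures with Fourier decay of exponent greater than $1$, or greater than $3/4$ in the plane.
\end{abstract}

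\maketitle

\section{Introduction}

Littlewood's conjecture predicts that $\liminf_{n\to\infty} n\|n\alp\|\cdot\|n\beta\|=0$ for all real $\alp$ and $\beta$, where $\|\cdot\|$ is the distance to $\bZ$. It is known to hold outside a set of Hausdorff dimension zero \cite{EKL}. A typical point does better by a power of $\log n$, and Gallagher \cite{Gal} found the precise rate.

Throughout, $k\ge2$ is an integer. Given $\psi:\bN\to[0,1)$, let $W_k^\times(\psi)$ consist of those $\bx\in\bR^k$ for which
\[
\|nx_1\|\cdots\|nx_k\|<\psi(n)
\]
holds infinitely often.

\begin{thm}[Gallagher, 1962]
Let $\psi$ be non-increasing. Then $W_k^\times(\psi)$ is Lebesgue null if
\begin{equation}\label{series}
\sum_{n=1}^\infty\psi(n)(\log n)^{k-1}
\end{equation}
converges, and conull if it diverges.
\end{thm}

\subsection{Multiplicative approximation on manifolds}

Let $\cV_k$ be the set of \emph{very well multiplicatively approximable} points: those for which $\|nx_1\|\cdots\|nx_k\|<n^{-1-\eps}$ infinitely often, for some $\eps>0$.

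\begin{thm}[Kleinbock--Margulis \cite{KM}, 1998]\label{KMthm}
On a non-degenerate submanifold of $\bR^k$, the set $\cV_k$ is null.
\end{thm}

Chow and Yu \cite[Conjecture 1.4]{CYu} conjectured that Gallagher's dichotomy holds on every non-degenerate manifold, and named this the Multiplicative Dream Theorem. The convergence half was proved by Beresnevich, Datta and Yang \cite{BDY}, and independently for smooth manifolds by Chow, Srivastava, Technau and Yu \cite{CSTY}.

On the divergence side, Chow and Yu \cite{CYu} treated hypersurfaces of non-zero Gaussian curvature for $k\ge5$, and generic hyperplanes for $k\ge9$. Datta and Jana \cite{DJ} have just settled non-degenerate $C^3$ planar curves, using an effective Ratner theorem. There are also results for axis-parallel lines \cite{BHV,CT} and for planar lines \cite{CYa}. All of these rely on curvature or on exact linearity.

\subsection{Rough graphs}

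We show that the divergence theory needs only slightly more than half a derivative. A function $f$ is \emph{$\gamma$-H\"older} if $|f(\alp)-f(\alp')|\ll|\alp-\alp'|^\gamma$.

\begin{thm}[Rough divergence theory]\label{Rough}
Let $f:[0,1]\to\bR^{k-1}$ be $\gamma$-H\"older, where $\gamma>1/2$. Let $\psi$ be non-increasing, and suppose \eqref{series} diverges. Then
\[
(\alp,f(\alp))\in W_k^\times(\psi)\cup\cV_k
\]
for almost all $\alp\in[0,1]$. In particular, for almost all $\alp$,
\begin{equation}\label{rate}
\liminf_{n\to\infty}n(\log n)^k\|n\alp\|\cdot\|nf_1(\alp)\|\cdots\|nf_{k-1}(\alp)\|=0.
\end{equation}
\end{thm}

If $\psi(n)\ge n^{-1-o(1)}$ then $\cV_k\subseteq W_k^\times(\psi)$, so $\cV_k$ can be omitted. The theorem covers nowhere differentiable curves, such as the graphs of the Weierstrass functions $\sum_n b^{-\gamma n}\cos(2\pi b^n\alp)$ with $b\ge2$ and $1/2<\gamma<1$. The exponent $1/2$ is the true threshold.

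\begin{thm}[Sharpness]\label{Sharp}
Let $k\ge2$.
\begin{enumerate}
\item[(a)] There exist a $\frac12$-H\"older function $f:[0,1]\to\bR^{k-1}$ and a non-increasing $\psi$, with \eqref{series} divergent, such that $(\alp,f(\alp))\notin W_k^\times(\psi)\cup\cV_k$ for a set of $\alp$ of positive measure.
\item[(b)] There exists $f:[0,1]\to\bR^{k-1}$, which is $\gamma$-H\"older for every $\gamma<1/2$, such that \eqref{rate} fails for a set of $\alp$ of positive measure.
\end{enumerate}
\end{thm}

By Fubini's theorem, Theorem \ref{Rough} extends to the graph of any Borel function $[0,1]^\ell\to\bR^{k-\ell}$ that is $\gamma$-H\"older in one of its variables, with $\gamma>1/2$. After permuting coordinates, a $C^1$ manifold is locally such a graph. Theorem \ref{KMthm} and the convergence theorem of \cite{BDY} therefore give the following.

\begin{cor}
Let $\psi$ be non-increasing. On a non-degenerate submanifold of $\bR^k$, the set $W_k^\times(\psi)$ is null if \eqref{series} converges, and conull if it diverges.
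\end{cor}

\subsection{More general measures}

Say that a Borel probability measure $\mu$ on $\bR^k$ is \emph{divergent Gallagher} if $\mu(W_k^\times(\psi)\cup\cV_k)=1$ for every non-increasing $\psi$ for which \eqref{series} diverges. Theorem \ref{Rough} is an instance of a criterion for this property.

Put $\bT=\bR/\bZ$ and $d=k-1$, and write $\bx=(\alp,\bbet)$ with $\bbet\in\bR^d$. For $\eps>0$ and $0<r<1/100$, let $\cT(r,\eps)$ be the class of continuous $F:\bT^k\to[0,1]$ such that
\[
|F(\alp,\bbet)-F(\alp,\bbet')|\le r^{-1/2-\eps}|\bbet-\bbet'|,
\qquad
\|F\|_A:=\sum_{\bxi\in\bZ^k}|\hat F(\bxi)|\le r^{-1-\eps}.
\]
We call $\mu$ \emph{parabolically uniform} if, for some $\eps>0$, we have
\begin{equation}\label{PU}
\int\bigl(F(\alp+h,\bbet)-F(\alp,\bbet)\bigr)\d\mu\ll(\log\log(1/r))^{-2}
\end{equation}
uniformly in $r$, in $F\in\cT(r,\eps)$ and in $|h|\le r$. Informally, shifting $\alp$ by $r$ goes unnoticed when $\bbet$ is seen only to precision about $\sqrt r$.

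\begin{thm}[Parabolic transference principle]\label{PTP}
Every parabolically uniform measure is divergent Gallagher.
\end{thm}

The variance transference principle of Chow and Yu \cite[Theorem 5.2]{CYu} applies when $k\ge3$ and $\hat\mu(\bxi)\ll|\bxi|^{-2}$. We need much less decay, and we can include the plane.

\begin{thm}[Fourier decay]\label{Fourier}
Suppose $\hat\mu(\bxi)\ll|\bxi|^{-\sigma}$ for non-zero $\bxi\in\bZ^k$, where $\sigma>3/4$ if $k=2$ and $\sigma>1$ if $k\ge3$. Let $\psi$ be non-increasing. Then $\mu(W_k^\times(\psi))$ is $0$ if \eqref{series} converges, and $1$ if it diverges.
\end{thm}

The criterion also reaches fractals with no structure at all, if we may shear them.

\begin{thm}[Arbitrary fractals]\label{Shear}
Let $3/2<s<2$, and let $\mu$ be a compactly supported probability measure on $\bR^2$ with $\iint|\bx-\by|^{-s}\d\mu(\bx)\d\mu(\by)<\infty$. Let $\mu_\omega$ be its image under $(\alp,\beta)\mapsto(\alp+\omega\beta,\beta)$. Then $\mu_\omega$ is divergent Gallagher for all $\omega\in\bR$ outside a set of Hausdorff dimension at most $4-2s$.
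\end{thm}

It was suggested in \cite[\S1.4.5]{CYu} that Gallagher's dichotomy might hold for all friendly measures, in the sense of \cite{KLW}. A simple example shows that some other hypothesis is needed.

\begin{prop}\label{Friendly}
There exist a friendly probability measure $\mu$ on $\bR^k$ and a non-increasing $\psi$, with \eqref{series} convergent, such that $\mu(W_k^\times(\psi))=1$.
\end{prop}

\subsection{The method}

A positive proportion of \eqref{series} comes from denominators $q\approx X$ for which each $\|q\beta_i\|$ is at least $X^{-\eta}$, however small the constant $\eta>0$ may be. Such a solution occupies a box with sides about $X^{-2}\times X^{-1}\times\cdots\times X^{-1}$. A graph of exponent greater than $1/2$ passes straight through these boxes, whereas a rougher graph can steer around them. The proof of Theorem \ref{PTP} has three steps.
\begin{enumerate}
\item Freeze $\bbet$, and confine $\alp$ to an interval of length $r=X^{-2+2\kappa}$, with $\kappa$ small. Show that the solutions fill the expected proportion of the interval, unless there is a much better approximation.
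\item Smooth the solution set. On each interval it depends on $\bbet$ only through $(q_1\bbet,q_2\bbet)\in\bT^{2d}$, for two integers $q_1$ and $q_2$, and this keeps its Fourier series sparse.
\item Pass to $\mu$ by a conditional Borel--Cantelli argument.
\end{enumerate}

The idea of transferring Lebesgue data to $\mu$ through smooth weights comes from \cite{CYu}. Here we use the second moment locally, before the transference, so that only bounded functions are ever integrated against $\mu$.

Very thin boxes were exploited by Chow and Yang \cite{CYa}, who used Str\"ombergsson's equidistribution theorem \cite{Str} for $\mathrm{SL}_2(\bR)\ltimes\bR^2$. Step (1) is close in spirit to that theorem and to its extension in \cite{SV}, and it likewise rests on Weil's bound for Kloosterman sums. We prove what we need directly by the delta method. As far as we recall, Str\"ombergsson, S\"odergren and Vishe have also used the delta method for such equidistribution problems.

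Theorem \ref{Sharp}(b) uses a potential function in the manner of Erd\H os and Selfridge \cite{ES}. Planar sets of full dimension on which the same limit inferior is positive were constructed by Bugeaud and Moshchevitin \cite{BM}.

\subsection{Open problems}

\subsubsection{Fourier thresholds}
We do not know whether the exponents in Theorem \ref{Fourier} are optimal.

\subsubsection{Shifts and exceptional points}
Unlike those of \cite{CYu}, our results are homogeneous. It would be good to allow a shift, and to remove $\cV_k$ from Theorem \ref{Rough} for irregular $\psi$.

\subsubsection{Convergence on rough graphs}
Some non-degeneracy is needed here, as $f=0$ shows. Does the convergence theory hold on Weierstrass graphs?

\subsection*{Organisation}
We carry out Step (3) in \S\ref{framework}. In \S\ref{sums} we bound some exponential sums, which we use for Step (1) in \S\ref{lebesgue}. Step (2) occupies \S\ref{smoothing}. The counterexamples are built in \S\ref{counter}, and the positive results are deduced in \S\ref{finale}.

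\subsection*{Notation}
We use the symbols $\ll$, $\asymp$ and $O$ in the usual way, with constants that may depend on $k$ and on fixed parameters. We write $e(x)=e^{2\pi ix}$ and $\mu(F)=\int F\d\mu$. Lebesgue measure in any dimension is $\lam$, and $|\cdot|$ is the supremum norm unless otherwise stated.

\section{A general framework}\label{framework}

The following is a functional relative of L\'evy's conditional Borel--Cantelli lemma.

\begin{lem}\label{BC}
Suppose $\mu$ satisfies \eqref{PU}, where $0<\eps\le1$. Let $r_j\in(0,1/100)$ satisfy $r_{j+1}\le r_j^{100/\eps}$. Let $\phi_j\in\cT(r_j,\eps/2)$ be $r_j^{-2}$-Lipschitz in $\alp$, and suppose
\[
\frac1{2r_j}\int_{-r_j}^{r_j}\phi_j(\alp+h,\bbet)\d h\ge p_j\ge0\qquad((\alp,\bbet)\in\bT^k),
\]
where $\sum_jp_j=\infty$. Then $\mu$ almost every $\bx$ has $\phi_j(\bx)>0$ for infinitely many $j$.
\end{lem}

\begin{proof}
Fix a large $j_0$, and put $\Pi_j=\prod_{j_0\le i<j}(1-\phi_i)$ for $j\ge j_0$. The norm $\|\cdot\|_A$ is submultiplicative. Hence $\|\Pi_j\|_A$, and the Lipschitz constants of $\Pi_j$ in $\alp$ and in $\bbet$, are at most $r_{j-1}^{-4}\le r_j^{-\eps/25}$. It follows that $F=\Pi_j\phi_j$ lies in $\cT(r_j,\eps)$, and that
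\[
F(\alp+h,\bbet)\ge\Pi_j(\alp,\bbet)\phi_j(\alp+h,\bbet)-r_j^{1/2}\qquad(|h|\le r_j).
\]
We average \eqref{PU} over $h$. Since $\log\log(1/r_j)\gg j$, this gives
\[
\mu(\Pi_j)-\mu(\Pi_{j+1})=\mu(F)\ge p_j\mu(\Pi_j)-O(j^{-2}).
\]
The left side telescopes, so $\sum_jp_j\mu(\Pi_j)<\infty$. The non-increasing sequence $\mu(\Pi_j)$ must therefore tend to zero. If $\phi_i(\bx)=0$ for all $i\ge j_0$, then $\Pi_j(\bx)=1$ for all $j$, so these $\bx$ form a null set.
\end{proof}

\section{Exponential sums}\label{sums}

We use the Erd\H os--Tur\'an--Koksma inequality in the following crude form. If $\nu$ is a finite measure on $\bT^n$, and $B\subseteq\bT^n$ is a box, and $J\ge1$, then
\begin{equation}\label{ETK}
\nu(B)-\lam(B)\nu(\bT^n)\ll_n\frac{\nu(\bT^n)}J+J^n\max_{0<|\bh|\le J}|\hat\nu(\bh)|.
\end{equation}
We also need the delta method of Duke, Friedlander and Iwaniec, as formulated by Marmon and Vishe \cite[\S1.1]{MV}.

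\begin{lem}\label{delta}
Let $N\ge1$ and $\tau>0$. There are functions $p_s(z)\ll1$ such that, for all $n\in\bZ$ and $L\ge1$,
\[
1_{n=0}=\sum_{s\le N}\ \sum_{\substack{b\bmod s\\(b,s)=1}}\int_{|z|<(sN)^{-1+\tau}}p_s(z)\,e((b/s+z)n)\d z+O_{L,\tau}(N^{-L}).
\]
\end{lem}

For $\bx\in\bR^4$, write $D(\bx)=x_1x_4-x_2x_3$.

\begin{thm}[Twisted determinant sums]\label{det}
Let $N$ be large, let $1\le U,K\le N^{1/10}$, and let $\Delta$ be a non-zero integer. Let $W$ be smooth and supported on $[-1,1]^4$, with partial derivatives of each order $j\ge0$ bounded by $O_j(U^j)$. Suppose $\bvt\in\bR^4$ satisfies
\begin{equation}\label{minor}
\max_{i\le4}\|s\vartheta_i\|>N^{-1/2}\qquad(1\le s\le K).
\end{equation}
Then, for any $\tau>0$,
\[
\sum_{\substack{\bn\in\bZ^4\\D(\bn)=\Delta}}W(\bn/N)e(\bvt\cdot\bn)\ll_\tau U^4|\Delta|^{1/2}N^{2+\tau}K^{-1/2}.
\]
\end{thm}

\begin{proof}
We may suppose that $\tau$ is small. Fix a smooth function $w$, supported on $[-2,2]$ and equal to $1$ on $[-1,1]$, and put $W_0(\bx)=\prod_{i\le4}w(x_i)$. Then
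\[
W(\bx)=W_0(\bx)\int_{\bR^4}\hat W(\bze)e(\bze\cdot\bx)\d\bze,\qquad\hat W(\bze)\ll_L(1+|\bze|/U)^{-L}.
\]
The range $|\bze|>N^{1/5}$ contributes $O(1)$ to our sum. In the remaining range, $\bvt+\bze/N$ satisfies \eqref{minor} with $N^{-1/2}/2$ on the right. Also $\|\hat W\|_1\ll U^4$. It therefore suffices to prove the bound without the factor $U^4$ for the weight $W_0$, under this weaker form of \eqref{minor}. Call the resulting sum $S$.

We apply Lemma \ref{delta} to $D(\bn)-\Delta$, and then Poisson summation modulo $s$. For $(b,s)=1$ and $\bj\in\bZ^4$, orthogonality gives
\[
\sum_{\by\bmod s}e\Bigl(\frac{bD(\by)+\bj\cdot\by}s\Bigr)=s^2e\Bigl(-\frac{\bar bD(\bj)}s\Bigr).
\]
The sum over $b$ is then a Kloosterman sum with arguments $\Delta$ and $D(\bj)$. By Weil's bound, it is $O(|\Delta|^{1/2}s^{1/2+\tau})$. Thus
\begin{equation}\label{afterWeil}
S\ll1+|\Delta|^{1/2}N^\tau\sum_{s\le N}s^{-3/2}\int_{|z|<(sN)^{-1+\tau}}\sum_{\bj\in\bZ^4}|\cI(z,\bvt-\bj/s)|\d z,
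\end{equation}
where
\[
\cI(z,\by)=\int_{\bR^4}W_0(\bx/N)e(zD(\bx)+\by\cdot\bx)\d\bx.
\]

This is a product of two double integrals. The one in $(x_1,x_4)$ equals
\[
N^2\int_\bR w(x)\,\hat w(-N^2zx-Ny_4)\,e(Ny_1x)\d x,
\]
and there are analogous formulae with $y_1$, $y_2$ or $y_3$ inside $\hat w$. Put $Z=1+N^2|z|$. As $\hat w$ decays rapidly, we always have $\cI(z,\by)\ll N^4Z^{-2}$, and moreover
\[
\cI(z,\by)\ll_LN^4(N|\by|)^{-L}\qquad(N|\by|>ZN^\tau).
\]
The points $\bvt-\bj/s$ are $N^{-1}$-separated. Up to an error $O(|\Delta|^{1/2})$, we may therefore restrict \eqref{afterWeil} to those $\bj$ with
\[
|s\bvt-\bj|\le sZN^{\tau-1}.
\]
Since $sZ\le2N^{1+2\tau}$, there are $O(N^{12\tau})$ of them. If $s\le K$ then, by our hypothesis on $\bvt$, there are none unless $Z\ge N^{1/3}$. Finally,
\[
\int_\bR Z^{-2}\d z\ll N^{-2},\qquad\int_{Z\ge N^{1/3}}Z^{-2}\d z\ll N^{-7/3}.
\]
Hence $S\ll|\Delta|^{1/2}N^{2+13\tau}(N^{-1/3}+K^{-1/2})$. Replacing $\tau$ by $\tau/13$ completes the proof.
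\end{proof}

\section{The Lebesgue case}\label{lebesgue}

\subsection{Local coordinates}

Fix $\kappa\in(0,1/10)$, and then fix $\eta>0$ sufficiently small in terms of $k$ and $\kappa$. In an expression $X^{O(\eta)}$, the implied constant depends only on $k$. Let $T$ be a large integer, and put
\[
X=2^T,\qquad r=\lceil X^{2-2\kappa}\rceil^{-1},\qquad N=X^{\kappa+3\eta},\qquad K=X^{\sqrt\eta},\qquad J=X^{(2d+1)\eta}.
\]
Thus $K$ dominates each power $X^{O(\eta)}$ that arises, but is a very small power of $N$. For the integers $m\in[T,(1+\eta)T)$, we are given weights $u_m$ such that
\begin{equation}\label{weights}
u_m\in\{0\}\cup[m^{-k-1},1],\qquad M:=\sum_mu_mm^d\le1.
\end{equation}

Let $\alp_0\in r\bZ\cap[0,1)$. The map
\[
(q,a)\mapsto\bigl(qr^{1/2},\,(q\alp_0-a)r^{-1/2}\bigr)
\]
sends $\bZ^2$ to a unimodular lattice. Choose a reduced basis $\bb_1,\bb_2$, so that $|\bb_1|\le|\bb_2|\le2/|\bb_1|$ in the Euclidean norm. Let $(q_1,a_1),(q_2,a_2)$ be the corresponding basis of $\bZ^2$. We call $\alp_0$ \emph{cuspidal} if $|\bb_1|<X^{-\eta}$. For the rest of this section we assume that it is not. Then $|\bb_i|\le2X^\eta$, so
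\begin{equation}\label{basis}
q_i\ll X^\eta r^{-1/2},\qquad q_i\alp-a_i\ll X^\eta r^{1/2}\qquad(i=1,2,\quad|\alp-\alp_0|\le r).
\end{equation}

Write $\bv=(q,a)\in\bZ^2$ as $n_1(q_1,a_1)+n_2(q_2,a_2)$. For $X\le Q\le X^{1+\eta}$, we have
\begin{equation}\label{coords}
\Bigl(\frac qQ,\frac{q\alp_0-a}{Qr}\Bigr)=\frac{n_1\bb_1+n_2\bb_2}{Qr^{1/2}}.
\end{equation}
If this vector lies in $[-3,3]^2$, then Cramer's rule gives $n_i\ll X^{\kappa+2\eta}$, so $|n_1|,|n_2|\le N$.

For $\bth=(\bth_1,\bth_2)\in\bT^d\times\bT^d$, define $\bth(\bv)=n_1\bth_1+n_2\bth_2$. Note that if $\bth=(q_1\bbet,q_2\bbet)$ then $\bth(\bv)=q\bbet$. We call $\bth$ \emph{resonant} if there exists $\bh\in\bZ^d$ with
\[
0<|\bh|\le K^2,\qquad\|\bh\cdot\bth_1\|,\|\bh\cdot\bth_2\|\le N^{-1/2}.
\]

A \emph{shape} is an integer vector $\bt=(m,t_1,\ldots,t_d)$ with $u_m>0$ and $2\le t_i\le\eta T$ for all $i$. To it we attach
\[
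Q=2^m,\qquad B_\bt=\prod_{i\le d}(2^{-t_i},2^{1-t_i}],\qquad\del_\bt=\lam(B_\bt)\ge X^{-d\eta},\qquad w_\bt=\frac{u_m}{Q^2\del_\bt}.
\]
Let $\cP_m$ be the set of primitive $(q,a)\in\bZ^2$ with $Q<q\le2Q$ and $|a/q-\alp_0|\le r/8$. The sets
\[
\cP_\bt=\{\bv\in\cP_m:\bth(\bv)\in B_\bt\}
\]
are pairwise disjoint. Define
\[
E(\bth)=\bigcup_\bt\ \bigcup_{(q,a)\in\cP_\bt}\Bigl[\frac aq-w_\bt,\frac aq+w_\bt\Bigr].
\]
As $w_\bt\le X^{-2+d\eta}$, this is contained in $[\alp_0-r/4,\alp_0+r/4]$.

\begin{thm}[Local lower bound]\label{local}
If $\bth$ is not resonant, then $\lam(E(\bth))\gg Mr$.
\end{thm}

Let $G$ be the sum of the indicator functions of the intervals that define $E(\bth)$. We will show that $\int G\asymp Mr$ and $\int G^2\ll Mr$. The theorem then follows from Cauchy--Schwarz. Observe that
\begin{equation}\label{mass}
\sum_\bt w_\bt\del_\bt Q^2=\sum_\bt u_m\asymp M.
\end{equation}

\subsection{The first moment}

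In the coordinates $(n_1,n_2)$, the set $\cP_m$ consists of the primitive points of a convex subset of $[-N,N]^2\setminus\{\mathbf 0\}$, whose area is $3Q^2r/8\gg N^2X^{-6\eta}$. M\"obius inversion gives
\[
\#\cP_m=\frac6{\pi^2}\cdot\frac{3Q^2r}8+O(N\log N)\asymp Q^2r.
\]

Now let $0<|\bh|\le J$, and apply M\"obius inversion to $\sum_{\bv\in\cP_m}e(\bh\cdot\bth(\bv))$. A common divisor $s>K$ contributes $O(N^2/s^2)$. If $s\le K$ then $|s\bh|\le K^2$, so $\|s\bh\cdot\bth_i\|>N^{-1/2}$ for some $i$. Summing a geometric series in $n_i$, we see that $s$ contributes $O(N^{3/2})$. The exponential sum is therefore $O(KN^{3/2}+N^2/K)=O(N^2/K)$. By \eqref{ETK},
\[
\#\cP_\bt=\del_\bt\,\#\cP_m+O(Q^2r/J+J^dN^2/K)\asymp\del_\bt Q^2r.
\]
With \eqref{mass}, this gives $\int G\asymp Mr$.

\subsection{The second moment}

Let $\bt,\bt'$ be shapes, possibly equal, with attached values $Q\le Q'$.

\begin{lem}\label{pairs}
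If $0<|\Delta|\le8X^{k\eta}$, then
\[
\#\{(\bv,\bv')\in\cP_\bt\times\cP_{\bt'}:\det(\bv,\bv')=\Delta\}\ll\del_\bt\del_{\bt'}QQ'r\sum_{s\mid\Delta}\frac1s.
\]
\end{lem}

\begin{proof}
Fix a smooth $\Omega:\bR^2\to[0,1]$, supported on $[1/2,3]\times[-1,1]$ and equal to $1$ on $[1,2]\times[-1/4,1/4]$. For each pair of integer vectors $\bv=(q,a)$ and $\bv'=(q',a')$ of determinant $\Delta$, primitive or not, place the mass
\[
\Omega\Bigl(\frac qQ,\frac{q\alp_0-a}{Qr}\Bigr)\,\Omega\Bigl(\frac{q'}{Q'},\frac{q'\alp_0-a'}{Q'r}\Bigr)
\]
at the point $(\bth(\bv),\bth(\bv'))$. This defines a measure $\nu$ on $\bT^{2d}$, and our count is at most $\nu(B_\bt\times B_{\bt'})$.

To bound the total mass, write $\bv=s\bv_0$ with $\bv_0$ primitive and $s\ge1$, so that $s\mid\Delta$. The fraction determined by $\bv_0$ is within $2r$ of $\alp_0$ and has denominator $\asymp Q/s$. By the spacing of fractions, there are $O(1+Q^2r/s^2)=O(Q^2r/s^2)$ choices for it. The determinant then fixes $\bv'$ modulo $\bv_0$, leaving $O(sQ'/Q)$ choices. Thus
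\[
\nu(\bT^{2d})\ll QQ'r\sum_{s\mid\Delta}s^{-1}.
\]

Let $\bn=(n_1,n_2,n_1',n_2')$ list the coordinates of $\bv$ and $\bv'$. Then $\det(\bv,\bv')=\pm D(\bn)$, with a fixed sign. By \eqref{coords}, the mass is $W(\bn/N)$, where $W$ is as in Theorem \ref{det} with $U=X^{4\eta}$. If $0<|(\bh,\bh')|\le J$, then
\[
\bvt=-(\bh\cdot\bth_1,\ \bh\cdot\bth_2,\ \bh'\cdot\bth_1,\ \bh'\cdot\bth_2)
\]
satisfies \eqref{minor}, because $\bth$ is not resonant. Theorem \ref{det}, with $\tau=\eta$, gives
\[
J^{2d}\hat\nu(\bh,\bh')\ll X^{O(\eta)}N^2K^{-1/2}\ll\del_\bt\del_{\bt'}QQ'r.
\]
Since $1/J\le\del_\bt\del_{\bt'}$, the lemma follows from \eqref{ETK}.
\end{proof}

Suppose the intervals attached to distinct vectors $\bv\in\cP_\bt$ and $\bv'\in\cP_{\bt'}$ meet. Their overlap is at most $2\min\{w_\bt,w_{\bt'}\}$. The vectors are primitive, with positive first coordinates, so
\[
0<|\det(\bv,\bv')|\le\Delta_0:=8QQ'\max\{w_\bt,w_{\bt'}\}\le8X^{k\eta}.
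\]
We have $\sum_{0<|\Delta|\le\Delta_0}\sum_{s\mid\Delta}s^{-1}\ll\Delta_0$. Lemma \ref{pairs} and \eqref{mass} now give
\[
\int G^2\ll\int G+r\sum_{\bt,\bt'}w_\bt w_{\bt'}\del_\bt\del_{\bt'}(QQ')^2\ll Mr+M^2r\ll Mr.
\]
This proves Theorem \ref{local}.

\section{Smoothing}\label{smoothing}

We keep the parameters of \S\ref{lebesgue}, taking $\kappa=\eps/(20k)$ for a given $\eps\in(0,1]$.

\begin{thm}\label{smooth}
There is a function $\phi\in\cT(r,\eps/2)$, which is $r^{-2}$-Lipschitz in $\alp$, such that
\begin{equation}\label{average}
\frac1{2r}\int_{-r}^r\phi(\alp+h,\bbet)\d h\gg M\qquad((\alp,\bbet)\in\bT^k).
\end{equation}
Moreover, if $\phi(\bx)>0$ then at least one of the following holds.
\begin{enumerate}
\item[(i)] For some $m$ with $u_m>0$ and some $q\in(2^m,2^{m+1}]$, we have $\prod_{i\le k}\|qx_i\|\le4^k2^{-m}u_m$.
\item[(ii)] For some positive integer $q\le X$, we have $q\prod_{i\le k}\|qx_i\|\le X^{-\eta}$.
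\end{enumerate}
\end{thm}

\begin{proof}
For each $\alp_0\in r\bZ\cap[0,1)$, let $\cS\subseteq\bT\times\bT^{2d}$ be the set of $(\alp,\bth)$ with $|\alp-\alp_0|\le r/4$ such that $\alp_0$ is cuspidal, or $\bth$ is resonant, or $\alp\in E(\bth)$. Put
\[
\rho=X^{-4\kappa},\qquad\cB=(-r\rho,r\rho)\times(-\rho,\rho)^{2d},\qquad\Phi_{\alp_0}=\frac{1_{\cS+\cB}*1_\cB}{\lam(\cB)}.
\]
This function takes values in $[0,1]$, equals $1$ on $\cS$, and vanishes outside $\cS+2\cB$. Its Lipschitz constants are $O(r^{-1}\rho^{-1})$ in $\alp$ and $O(\rho^{-1})$ in $\bth$. If $\alp_0$ is cuspidal, then it does not depend on $\bth$. By Cauchy--Schwarz and Parseval,
\[
\|\Phi_{\alp_0}\|_A\le\bigl(\lam(\cS+\cB)/\lam(\cB)\bigr)^{1/2}\le\rho^{-k}.
\]

Recalling that $q_1$ and $q_2$ depend on $\alp_0$, define
\[
\phi(\alp,\bbet)=\sum_{\alp_0}\Phi_{\alp_0}(\alp,q_1\bbet,q_2\bbet).
\]
The summands have disjoint supports in $\alp$, so $0\le\phi\le1$ and $\phi$ is $r^{-2}$-Lipschitz in $\alp$. By \eqref{basis}, its Lipschitz constant in $\bbet$ is $O(\rho^{-1}X^\eta r^{-1/2})$. Composing with a homomorphism of tori does not increase $\|\cdot\|_A$, so $\|\phi\|_A\le r^{-1}\rho^{-k}$. As $X\le1/r$, we obtain $\phi\in\cT(r,\eps/2)$. Any arc of length $2r$ contains one of the arcs $[\alp_0-r/4,\alp_0+r/4]$, so \eqref{average} follows from Theorem \ref{local} and the definition of $\cS$.

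Now suppose $\phi(\alp,\bbet)>0$. For some $\alp_0$ and some $(\alp',\bth)\in\cS$, we then have
\[
|\alp-\alp'|<2r\rho,\qquad|q_i\bbet-\bth_i|<2\rho\quad(i=1,2),
\]
where distances are taken on the torus. There are three cases.

\emph{Case 1: $\alp_0$ is cuspidal.} Here $|q_1|<X^{-\eta}r^{-1/2}$ and $|q_1\alp-a_1|<2X^{-\eta}r^{1/2}<1$. Hence $q_1\ne0$, and $q=|q_1|$ satisfies (ii).

\emph{Case 2: $\alp_0$ is not cuspidal, and $\bth$ is resonant.} For some $\bh$ with $0<|\bh|\le K^2$, we have $\|q_i\bh\cdot\bbet\|\le2N^{-1/2}$ for $i=1,2$. By symmetry, we may suppose that $h_d\ne0$. Put $\del=N^{-1/(2d)}$. The pigeonhole principle supplies integers $n_1,n_2\ll\del^{-(d-1)/2}$, not both zero, such that
\[
(q_0,a_0)=n_1(q_1,a_1)+n_2(q_2,a_2)
\]
has $\|q_0\beta_i\|\le\del$ for all $i<d$. Also $\|q_0\bh\cdot\bbet\|\ll\del^{(d+1)/2}\le\del$. By \eqref{basis} we have $|q_0\alp-a_0|<1$, so $q_0\ne0$. Put $q=|h_dq_0|$. Then $q\le X$, and
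\[
q\|q\alp\|\ll K^4X^{2\eta}\del^{1-d},\qquad\|q\beta_i\|\ll K^2\del\quad(1\le i\le d).
\]
The product of these is $O(K^{2d+4}X^{2\eta}\del)$. Since $\eta$ is small in terms of $\kappa$, we obtain (ii).

\emph{Case 3: $\alp_0$ is not cuspidal, and $\alp'\in E(\bth)$.} Take $\bv=(q,a)\in\cP_\bt$ with $|\alp'-a/q|\le w_\bt$. By \eqref{weights}, we have $w_\bt\ge m^{-k-1}X^{-2-2\eta}\ge2r\rho$, so $\|q\alp\|\le4Qw_\bt$. Further,
\[
|q\bbet-\bth(\bv)|\le4N\rho\le X^{-\eta},
\]
so $\|q\beta_i\|\le2^{2-t_i}$ for all $i$. Multiplying these bounds gives (i).
\end{proof}

\section{Counterexamples}\label{counter}

In this section, dyadic cubes are closed. Put
\[
\cO(q,y)=\{\bbet\in\bR^d:\|q\beta_1\|\cdots\|q\beta_d\|\le y\}.
\]

\begin{lem}\label{obstacle}
Let $Q\ge2$ be a power of two, let $q\le Q$ and $y\ge Q^{-2}$, and let $C\subseteq[0,1]^d$ be a dyadic cube of side at least $1/q$. Among the dyadic subcubes of $C$ of side $Q^{-3}$, the proportion that meet $\cO(q,y)$ is $O(y(\log Q)^{d-1})$.
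\end{lem}

\begin{proof}
The product $\prod_i\|q\beta_i\|$ varies by at most $dQ^{-2}\le dy$ on each subcube. The subcubes in question therefore lie in $\cO(q,ky)$. This set is $q^{-1}\bZ^d$-periodic, with density $O(y(\log Q)^{d-1})$.
\end{proof}

A H\"older function on a subset of $[0,1]$ extends to $[0,1]$, by continuity and linear interpolation, with the same exponents. For Theorem \ref{Sharp}, it is thus enough to define $f$ on a set of positive measure.

\subsection{The endpoint}

We prove Theorem \ref{Sharp}(a). For $j\ge10$, choose powers of two $Q_j$ with $\log Q_j\ge2^{7j}$ and $Q_{j+1}\ge Q_j^{100}$. Put $Q_9=0$ and
\[
h_j=4^j/Q_j,\qquad\ell_j=2^jh_j^2.
\]
With $c>0$ a small constant, let $\psi=\max\{\psi_0,\psi_1\}$, where
\[
\psi_0(q)=\frac c{Q_j(\log Q_j)^d}\quad(Q_{j-1}<q\le Q_j),\qquad\psi_1(q)=\frac1{q(\log3q)^{k+1}}.
\]
Then $\psi$ is non-increasing, the series \eqref{series} diverges, and $\cV_k\subseteq W_k^\times(\psi)$.

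By the first Borel--Cantelli lemma, almost every $\alp$ satisfies
\begin{equation}\label{typical}
\|q\alp\|\ge4^{-j}/Q_j\quad(q\le Q_j),\qquad\|q\alp\|>1/Q_j\quad(q\le4^{-j}Q_j)
\end{equation}
for all large $j$. Call a dyadic interval $I$ of length $\ell_j$ \emph{good} if some $\alp\in I$ satisfies \eqref{typical}. For such $I$ and $\alp$, put
\[
z_q=\max\Bigl\{4^{-j}/Q_j,\ \inf_{\alp'\in I}\|q\alp'\|\Bigr\}.
\]
By Dirichlet's theorem and \eqref{typical}, there is a reduced fraction $a_*/q_*$ within $1/(q_*Q_j)$ of $\alp$, with $4^{-j}Q_j<q_*\le Q_j$. Hence
\[
\#\{q\le Q_j:\|q\alp\|\le z\}\ll(Q_j/q_*)(q_*z+1)\ll Q_jz+4^j.
\]
So $O(2^{5j})$ values of $q\le Q_j$ have $\|q\alp\|\le2Q_j\ell_j$, and all others have $z_q\ge\|q\alp\|/2$. Summing dyadically, we get
\[
\sum_{q\le Q_j}z_q^{-1}\ll2^{7j}Q_j+Q_j\log Q_j\ll Q_j\log Q_j.
\]
Say that a dyadic cube of side $Q_j^{-3}$ is \emph{free} for $I$ if it misses $\cO(q,\psi_0(q)/z_q)$ whenever $4^{-j}Q_j<q\le Q_j$. By Lemma \ref{obstacle}, in any dyadic cube of side $h_j$, the proportion of subcubes that are not free is $O(c)$. We choose $c$ so that this is at most $1/2$.

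We now select the binary digits of $f(\alp)\in[0,1]^d$ at random, in order. The digits that refine a cube of side $h_j$ to one of side $Q_j^{-3}$ are chosen separately for each dyadic interval $I$ of length $\ell_j$, and are shared by all $\alp\in I$. If $I$ is good, we pick uniformly among the free subcubes. Otherwise we pick uniformly among all subcubes. The remaining digits are uniform and independent, and are shared by all $\alp\in[0,1]$.

For fixed $\alp$, the law of the chosen cube of side $h_{j+1}\le Q_j^{-3}$ is at most $2^j$ times the uniform law. If $\alp$ is also uniformly random, and $q\le Q_j$, it follows that
\[
\mathbb P\Bigl(\|q\alp\|\prod_{i\le d}\|qf_i(\alp)\|<y\Bigr)\ll2^j(y+q^{-2})(\log2q)^d.
\]
We apply this with $y=\psi_1(q)$ for $Q_{j-1}<q\le Q_j$, and with $y=\psi_0(q)$ for $Q_{j-1}<q\le4^{-j}Q_j$. Both sums, over all $j$ and $q$, converge. Almost surely, then, only finitely many of these events occur. In the remaining range $4^{-j}Q_j<q\le Q_j$, if $\alp$ satisfies \eqref{typical} then $\|q\alp\|\ge z_q$, and freeness gives $\|q\alp\|\prod_i\|qf_i(\alp)\|>\psi_0(q)$. By Fubini's theorem, we can fix the digits so that $(\alp,f(\alp))\notin W_k^\times(\psi)$ for almost all $\alp$.

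Let $\cK$ be the set of $\alp\in[0,1]$ whose distance from $\ell_j\bZ$ is at least $h_j^2$ for every $j$. Then $\lam(\cK)\ge1-\sum_{j\ge10}2^{1-j}>1/2$. Given distinct $\alp,\alp'\in\cK$, take the least $j$ for which they lie in different dyadic intervals of length $\ell_j$. Then
\[
|f(\alp)-f(\alp')|\le h_j\le|\alp-\alp'|^{1/2}.
\]
Restricting $f$ to $\cK$ completes the proof.

\subsection{The logarithmic rate}

We prove Theorem \ref{Sharp}(b). By a theorem of Kruse \cite{Kru}, see also \cite{BHV}, almost every $\alp$ satisfies
\begin{equation}\label{Kruse}
\sum_{q\le Q}\frac1{q\|q\alp\|}\le A(\log2Q)^2\qquad(Q\ge1)
\end{equation}
for some $A=A(\alp)$. Fix $A$ so that \eqref{Kruse} holds on a set $\cK_0\subseteq[0,1]$ of measure at least $1/2$. Let $c>0$ be small, and then let $n_0$ be large.

On $\cK_0$ we have $\|q\alp\|\gg q^{-1}(\log2q)^{-2}$. We can thus choose a non-increasing sequence of powers of two $\ell_m\asymp4^{-m}m^{-2}$ such that
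\[
\|q\alp'\|\le2\|q\alp\|\qquad(q<2^{m+1},\quad\alp,\alp'\in\cK_0,\quad|\alp-\alp'|\le\ell_m).
\]
In each dyadic interval of length $\ell_m$ that meets $\cK_0$, select a point of $\cK_0$. For $\alp\in\cK_0$, let $\alp_m$ be the point selected in its interval. For $m\ge n_0$ and $2^m\le q<2^{m+1}$, put
\[
y_q=\frac c{qm^k\|q\alp_m\|},
\]
and let $\cO_q$ be the union of the dyadic cubes of side $2^{-3m-3}$ that meet $\cO(q,y_q)$. For a cube $C$, define
\[
\Psi_n(C)=\sum_{n_0\le m\le n}m\sum_{2^m\le q<2^{m+1}}\frac{\lam(C\cap\cO_q)}{\lam(C)}.
\]

Start from $C_{n_0}=[0,2^{-n_0}]^d$. Let $C_{n+1}$ be the first dyadic child of $C_n$, in a fixed order, that minimises $\Psi_n$. Let $f(\alp)$ be the point common to all of the $C_n$. By averaging, $\Psi_n(C_{n+1})\le\Psi_n(C_n)$. Lemma \ref{obstacle} bounds the new terms at each step. Hence, by \eqref{Kruse} and partial summation,
\[
\Psi_n(C_n)\ll\sum_{n_0\le m\le n}m^d\sum_{2^m\le q<2^{m+1}}y_q\ll c\sum_{m\le n}\frac1m\sum_{2^m\le q<2^{m+1}}\frac1{q\|q\alp\|}\ll cn.
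\]
For small $c$, we therefore have $\Psi_n(C_n)\le n/5$.

If $2^m\le q<2^{m+1}$ and $C_{3m+3}$ met $\cO(q,y_q)$, then $\Psi_{3m+3}(C_{3m+3})\ge m$, which is impossible. Thus
\[
qm^k\|q\alp\|\prod_{i\le d}\|qf_i(\alp)\|\ge c/2\qquad(m\ge n_0),
\]
so \eqref{rate} fails throughout $\cK_0$.

Finally, remove from $\cK_0$ the points within $\ell_n/n^2$ of $\ell_n\bZ$, for each $n\ge n_0$. A set of positive measure remains. The cube $C_n$ depends only on the dyadic interval of length $\ell_n$ that contains $\alp$. On the remaining set, $|\alp-\alp'|<\ell_n/n^2$ therefore implies $|f(\alp)-f(\alp')|\le2^{-n}$. As $\ell_n/n^2\asymp4^{-n}n^{-4}$, the function $f$ is $\gamma$-H\"older there for every $\gamma<1/2$.

\subsection{A friendly measure}

We prove Proposition \ref{Friendly}. Put $p=4^{-1/(k+2)}$. Generate a random integer by choosing $j\ge1$ with probability $(1-p)p^{j-1}$, and then forming
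\[
a=4^j+\sum_{0\le i<j}e_i4^i,
\]
with the $e_i$ independent and uniform in $\{0,2\}$. Let $\nu$ be the law of the continued fraction $\alp=[0;a_1,a_2,\ldots]$, where the $a_n$ are independent copies of $a$.

This is a Cantor measure on a binary tree of intervals. To see this, let $g(y)=[0;a_1,\ldots,a_n+y]$. The interval $g([0,4^{-j}])$ has two children, namely $g([0,4^{-j-1}])$ and the image of $[4^j,2\cdot4^j]$ under $x\mapsto g(1/x)$. In the latter we pass $j$ times to the first or third quarter in $x$, arriving at some $[a,a+1]$. We trim this to $[a,a+1/4]$, and begin again with $a_{n+1}=a$.

By bounded distortion, the two children of an interval and the gap between them are all comparable in length to that interval. The branching probabilities lie in $\{p,1-p,1/2\}$. For $x$ in the support, $\nu(B(x,\rho))$ is therefore comparable to the mass of the largest interval of the tree that contains $x$ and has length at most $\rho$. Consequently, for some $c>0$,
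\[
\nu(B(x,2\rho))\ll\nu(B(x,\rho)),\qquad\nu(B(x,t\rho))\ll t^c\nu(B(x,\rho))\qquad(0<t,\rho<1).
\]
So $\nu$ is Federer and absolutely decaying, and hence friendly. A product of friendly measures is friendly \cite[Theorem 2.4]{KLW}, and we take $\mu=\nu^{\otimes k}$.

Let $q_n$ be the denominators of the convergents to $\alp$. Since $\log a$ has finite mean, almost surely $\log q_n\ll_\alp n$. Since $\mathbb P(a_n\ge n^{k+2})\ge1/n$, almost surely $a_n\ge n^{k+2}$ infinitely often. For these $n$, we have $q_{n-1}\|q_{n-1}\alp\|<n^{-k-2}$. Thus $\mu(W_k^\times(\psi_1))=1$, where $\psi_1(q)=q^{-1}(\log3q)^{-k-1}$.

\section{The finale}\label{finale}

\subsection{The transference principle}

We prove Theorem \ref{PTP}. Decreasing $\eps$ preserves \eqref{PU}, so assume that $\eps\le1$. Take $\kappa$ and $\eta$ as in \S\ref{smoothing}. Let $T_1$ be a large integer, and let $T_{i+1}=\lceil(1+\eta)T_i\rceil$.

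Begin with $u_m=8^{-k}2^m\psi(2^{m+1})$. By monotonicity and the divergence of \eqref{series}, we have $\sum_mu_mm^d=\infty$. Whenever the block sum
\[
M_i=\sum_{T_i\le m<T_{i+1}}u_mm^d
\]
exceeds $1$, divide the weights in that block by it. Then replace each $u_m<m^{-k-1}$ by $0$, which costs at most $\sum_mm^{-2}$ in total. Each block now satisfies \eqref{weights}, and still $\sum_iM_i=\infty$.

Theorem \ref{smooth}, with $T=T_i$, provides a scale $r_i$ and a function $\phi_i$. For a large constant $L\in\bN$, we have $r_{i+L}\le r_i^{100/\eps}$ for all $i$. The series $\sum_iM_i$ diverges along some residue class modulo $L$, and we apply Lemma \ref{BC} along that class. For $\mu$ almost all $\bx$, one of the alternatives in Theorem \ref{smooth} therefore holds for infinitely many $i$.

If it is (i), then infinitely many $q$ satisfy
\[
\prod_{j\le k}\|qx_j\|\le2^{-k}\psi(2^{m+1})<\psi(q),
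\]
so $\bx\in W_k^\times(\psi)$. If it is (ii), then either the product vanishes for some $q$ and all of its multiples, or infinitely many distinct $q$ make it at most $q^{-1-\eta}$. In both cases $\bx\in\cV_k$.

\subsection{Rough graphs}

For Theorem \ref{Rough}, let $\mu$ be the image of Lebesgue measure on $[0,1]$ under $\alp\mapsto(\alp,f(\alp))$. Let $F\in\cT(r,\eps)$ and $|h|\le r$. On substituting $\alp-h$ for $\alp$ in the first term, we find that
\[
\int_0^1F(\alp+h,f(\alp))\d\alp-\int_0^1F(\alp,f(\alp))\d\alp\ll r+r^{\gamma-1/2-\eps}.
\]
So \eqref{PU} holds for any $\eps<\gamma-1/2$, and Theorem \ref{PTP} applies. To obtain \eqref{rate}, take $\psi(n)=(n(\log n)^k\log\log n)^{-1}$ for large $n$.

\subsection{Fourier decay}

We prove Theorem \ref{Fourier}, assuming as we may that $\sigma<k$. The convergence part needs only $\sigma>k/(k+1)$. It is due to Chow and Yu \cite[Theorem 4.1 and \S7.3]{CYu}, and we recall the argument.

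We may enlarge $\psi$ so that $\psi(n)\ge n^{-1}(\log3n)^{-k-1}$. The set where $\prod_i\|nx_i\|<\psi(n)$ is covered by $O((\log2n)^{k-1})$ sets of the form $\{\|nx_i\|\le\del_i\ \forall i\}$, with $\del_i\le1$ and $\del:=\del_1\cdots\del_k\ll\psi(n)$. We majorise each by a product of Fej\'er kernels, and use $|\bh|^k\ge\prod_i\max\{1,|h_i|\}$ for $\bh\ne\mathbf 0$. Its measure is then at most a constant times
\[
\del+\del n^{-\sigma}\sum_{\substack{\bh\ne\mathbf 0\\|h_i|\le1/\del_i}}|\bh|^{-\sigma}\ll\del+n^{-\sigma}\del^{\sigma/k}\ll\psi(n).
\]
The first Borel--Cantelli lemma gives the convergence part. In particular, $\mu(\cV_k)=0$.

It remains to verify \eqref{PU}. Its left side is
\begin{equation}\label{expansion}
\sum_{\bxi\in\bZ^k}\hat F(\bxi)\,(e(h\xi_1)-1)\,\hat\mu(-\bxi).
\end{equation}
Suppose $\sigma>1$, and put $R=r^{-1/(2k)}$. Each term with $|\bxi|\le R$ is $O(r)$, so these contribute $O(r^{1/2})$. The others contribute
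\[
O(rR^{1-\sigma}\|F\|_A)=O(r^{(\sigma-1)/(2k)-\eps}).
\]
This is satisfactory when $\eps$ is small.

Now let $k=2$, and put $B=r^{-1/2-2\eps}$. Convolving $F$ in $\beta$ with the Fej\'er kernel of order $\lfloor B\rfloor$ changes it uniformly by $O(r^{-1/2-\eps}B^{-1}\log B)=O(r^{\eps/2})$. By Cauchy--Schwarz and Parseval, \eqref{expansion} is therefore $O(r^{\eps/2}+\cE(\mu,r)^{1/2})$, where
\begin{equation}\label{energy}
\cE(\mu,r)=\sum_{\xi_1\in\bZ}\ \sum_{|\xi_2|\le B}\min\{1,r|\xi_1|\}^2|\hat\mu(\bxi)|^2.
\end{equation}
If $3/4<\sigma\le1$ then $\cE(\mu,r)\ll Br^{2\sigma-1}=r^{2\sigma-3/2-2\eps}$, which again suffices. Theorem \ref{PTP} completes the proof.

\subsection{Arbitrary fractals}

Finally, we prove Theorem \ref{Shear}. Write $\langle\bze\rangle=1+|\bze|$. The energy hypothesis gives
\[
\int_{\bR^2}|\hat\mu(\bze)|^2\langle\bze\rangle^{s-2}\d\bze<\infty.
\]
Fix $t\in(4-2s,1)$, and then $\eps>0$ with $s-2+t/2\ge4\eps$. Let $\nu$ be a compactly supported probability measure on $\bR$ such that $\nu(I)\ll\lam(I)^t$ for all intervals $I$.

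We have $\hat\mu_\omega(\bxi)=\hat\mu(\xi_1,\xi_2+\omega\xi_1)$. As $\mu$ has compact support, $\hat\mu$ is its own convolution with a Schwartz function, so $|\hat\mu(\by)|^2\ll\int|\hat\mu(\bze)|^2\langle\bze-\by\rangle^{-10}\d\bze$. Inserting this into \eqref{energy} gives, for bounded $\omega$,
\[
\cE(\mu_\omega,r)\ll\int_{\bR^2}|\hat\mu(\bze)|^2\min\{1,r\langle\bze\rangle\}^2\Bigl(1+\frac{|\zeta_2-\omega\zeta_1|}B\Bigr)^{-2}\d\bze.
\]
The $\nu$-average of the last factor is $O((B/\langle\bze\rangle)^t)$. Therefore
\[
\int\cE(\mu_\omega,r)\d\nu(\omega)\ll B^t\sup_{z\ge1}z^{2-s-t}\min\{1,rz\}^2=B^tr^{s-2+t}\le r^{2\eps}.
\]

By Markov's inequality and the first Borel--Cantelli lemma, the Borel set
\[
\{\omega:\cE(\mu_\omega,2^{-n})>2^{-\eps n}\text{ for infinitely many }n\}
\]
is null for every such $\nu$. By Frostman's lemma, its dimension is at most $t$. Outside it we have $\cE(\mu_\omega,r)\ll r^\eps$ for all small $r$, because $\cE(\mu_\omega,r)\le4\cE(\mu_\omega,2^{-n})$ when $2^{-n}\le r\le2^{1-n}$. So $\mu_\omega$ is parabolically uniform, and Theorem \ref{PTP} applies. Letting $t\to4-2s$ completes the proof.

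\end{document}
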